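\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\def\pee#1{\hbox{$ {\mathbf P}^{#1}$}}
\newcommand\C{{\mathbf C}}
\newcommand\Z{{\mathbf Z}}
\newcommand\sA{{\mathcal A}}
\newcommand\sE{{\mathcal E}}
\newcommand\sO{{\mathcal O}}
\newcommand\ft{{\mathfrak t}}
\newcommand\db{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}


\begin{document}
\title{Low rank bundles on \pee n with a $\C^*$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
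\maketitle

\begin{abstract}
This paper concerns vector bundles on complex projective space that are invariant under a non-trivial action of $\C^*$, with arbitrary weights. We prove Hartshorne's conjecture on rank two bundles in this case: such a bundle on \pee n splits as soon as $n\geq 4$. For any rank $r$ and $n\geq 2r$, we prove that an invariant bundle has the Chern classes of a sum of line bundles, and that it splits if it is semistable. The bound $n\geq 2r$ is sharp for $r=2$ and $r=3$.
\end{abstract}

\section*{Introduction}

Hartshorne \cite{Ha} conjectured that every rank two bundle $\sE$ on \pee n splits when $n\geq 7$. The conjecture is open, and splitting has been established only under additional hypotheses. Barth and Van de Ven \cite{B-V} assume that $n$ is large compared with the numerical invariants of $\sE$. Another line of work, which begins with Horrocks \cite{H1} and the Syzygy Theorem \cite{E-G}, assumes that some of the intermediate cohomology modules vanish. Mohan Kumar, Peterson and Rao \cite{M-P-R} treat the case where only $H^1_*(\sE)$ and $H^{n-1}_*(\sE)$ may be non-zero, and Malaspina and Rao \cite{M-R} allow one more pair $H^k_*(\sE), H^{n-k}_*(\sE)$ when $n\geq 4k$. These theorems exclude monads of certain shapes.

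One may instead leave the shape of the monad free and assume that its matrices are homogeneous for a second grading of the variables. This makes $\sE$ invariant under a torus, and such gradings are present in many of the classical constructions of bundles of small rank. Kaneyama \cite{Kan} and Klyachko \cite{Kl} proved that a bundle of rank less than $n$ splits if it is invariant under the full $n$-dimensional torus. Ilten and S\"uss \cite{I-S} extended this to certain special subtori. In rank two the subject goes back to Bertin and Elencwajg \cite{B-E}, and Stapleton \cite{St} gives a short proof of splitting for the action of $\C^*$ that fixes a hyperplane pointwise. For a one-dimensional torus with general weights the situation is different. The fixed points may be isolated and the orbits move in a family of dimension $n-1$, so that the bundle is not described by combinatorial data.

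Here we consider an arbitrary non-trivial action of $\C^*$. We prove that an invariant rank two bundle on \pee n, $n\geq 4$, is split (Theorem \ref{rank two}). Nothing is assumed about its cohomology, Chern classes or stability. For an invariant bundle of rank $r$, with $n\geq 2r$, we prove that the Chern roots are integers (Theorem \ref{integer roots}), and deduce that the bundle splits if it is semistable (Corollary \ref{semistable}). The hypotheses are needed: there are stable invariant bundles of rank two on \pee 3 and of rank three on \pee 5, and the Horrocks--Mumford bundle \cite{H-M} on \pee 4 has a large finite group of symmetries. The paper does not settle the conjecture for bundles without such a symmetry, and for unstable bundles of rank at least three it falls short of splitting.

The proof rests on a new set of relations among multigraded Betti numbers. We write down the Cayley--Hamilton identity for the equivariant Atiyah class, multiply it by powers of a second, independent copy of that class, and take the trace. The inequality $n\geq 2r$ leaves enough room, among the vanishing cohomology groups of $\C^{n+1}\setminus\{0\}$, to carry the result to the origin. In rank two the relations are used twice, the second time for a degeneration of $\sE$ with more symmetry.

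\section{Chern polynomials for multigraded bundles on \pee n}

We work over $\C$, with $n\geq 2$. Let $S=\C[X_0,\dots,X_n]$ and $U=\C^{n+1}\setminus\{0\}$. Suppose that $S$ is graded by a lattice $\Gamma$, with $\deg X_j=\chi_j$. We always assume that this grading refines the standard one, that is, some homomorphism $\Gamma\to\Z$ sends every $\chi_j$ to $1$. Put $\ft=\Hom(\Gamma,\C)$. We view $\chi\in\Gamma\otimes\C$ as a linear function on $\ft$, and $\tau\in\ft$ as a linear function on $\Gamma\otimes\C$.

Throughout this section, $M$ is a finitely generated $\Gamma$-graded $S$-module which is locally free of rank $r\geq1$ on $U$. Take a minimal graded free resolution
$$0\to F_m\to\dots\to F_1\to F_0\to M\to 0,\qquad F_i=\bigoplus_\chi S(-\chi)^{\beta_{i,\chi}},$$
and set $\beta_\chi=\sum_i(-1)^i\beta_{i,\chi}$. For a polynomial function $f$ on $\Gamma\otimes\C$, let
$$\Lambda(f)=\sum_\chi\beta_\chi f(\chi).$$
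In particular $\Lambda(1)=r$.

\begin{definition}
Define forms $c_i$ of degree $i$ on $\ft$ by $\sum_i c_it^i=\prod_\chi(1+\chi t)^{\beta_\chi}$. The Chern polynomial of $M$ is
$$P(x)=x^r-c_1x^{r-1}+\dots+(-1)^rc_r.$$
We write $P_\tau(x)\in\C[x]$ for its value at $\tau\in\ft$.
\end{definition}

By Newton's identities, the $k$-th power sum of the roots of $P_\tau$ is $\Lambda(\tau^k)$ for $0\leq k\leq r$.

We will compute $\Lambda$ by means of a Dolbeault form of the Atiyah class \cite{A}. For a single vector field, the construction below is that of Bott \cite{Bo} and of Carrell and Lieberman \cite{C-L}. We use two vector fields, each with its own set of differentials. Traces of Atiyah classes that are not fully antisymmetrized also occur in Kapranov \cite{Kap}.

Fix $\tau,\tau'\in\ft$. Let $\sA$ be the graded commutative algebra obtained from the smooth $(0,*)$-forms on $U$ by adjoining exterior variables $\theta_0,\dots,\theta_n,\theta_0',\dots,\theta_n'$ of degree $-1$. Let $\iota$ be the odd derivation which kills the $(0,*)$-forms and satisfies
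$$\iota\theta_j=\chi_j(\tau)X_j,\qquad \iota\theta_j'=\chi_j(\tau')X_j.$$
Extend $\db$ by $\db\theta_j=\db\theta_j'=0$. Then $\delta=\db+\iota$ is a derivation of degree $1$ with $\delta^2=0$. Let $W_k\subset\sA$ consist of the elements which have degree at most $k$ as polynomials in the variables $\theta,\theta'$. We have $\delta W_k\subset W_k$ and $W_kW_l\subset W_{k+l}$.

For $\delta$-closed elements $\alpha,\beta\in W_k$ of degree zero, write $\alpha\equiv_k\beta$ if $\alpha-\beta\in\delta W_k$. By the Leibniz rule,
\begin{equation}\label{product}
\alpha\equiv_k\beta\ \text{ and }\ \alpha'\equiv_l\beta'\quad\text{imply}\quad\alpha\alpha'\equiv_{k+l}\beta\beta'.
\end{equation}

\begin{lemma}\label{constants}
If $c\in\C$ and $c\equiv_n0$, then $c=0$.
\end{lemma}
\begin{proof}
Write $c=\delta\eta$, with $\eta$ of degree $-1$. Then $\eta=\eta_1+\dots+\eta_p$ with $p\leq n$, where $\eta_i$ is homogeneous of degree $i$ in $\theta,\theta'$ and has $(0,i-1)$-forms as coefficients. The part of $\delta\eta$ of degree $p$ in $\theta,\theta'$ is $\db\eta_p$, which must vanish. Recall that $H^q(U,\sO_U^{an})=0$ for $0<q<n$. So if $p\geq2$ we can write $\eta_p=\db\gamma$, and replacing $\eta$ by $\eta-\delta\gamma$ lowers $p$. We may therefore assume that $p=1$. The coefficients of $\eta$ are then holomorphic, and they extend to $\C^{n+1}$ by Hartogs' theorem. The function $c=\iota\eta$ vanishes at the origin.
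\end{proof}

Let $E$ be the holomorphic bundle on $U$ defined by $M$. Let $G$ denote either $E$, or the complex $F$ restricted to $U$, with $F_i$ placed in degree $-i$. Write $D$ for the differential of $G$, which is zero if $G=E$, and put $\bar D=\db+D$. We use the usual sign rules and graded commutators. Then $\sA\otimes\End G$ is a differential graded algebra with differential $\delta=[\bar D,\ \cdot\ ]+\iota$. The notation $\equiv_k$ and the rule (\ref{product}) apply to it as well.

The grading gives an operator $L_\tau$, which multiplies a homogeneous section of degree $\chi$ by $\chi(\tau)$. It extends to smooth sections of $G$ by the Leibniz rule for the holomorphic vector field $\sum_j\chi_j(\tau)X_j\,\partial/\partial X_j$. Choose also a smooth connection on each term of $G$, and let $\nabla_j$ be the covariant derivative along $\partial/\partial X_j$. We let $L_\tau$ and $\nabla_j$ act on $G$-valued $(0,*)$-forms coefficientwise, with respect to the $d\bar X_i$. Then $L_\tau$ commutes with $\bar D$, and the operators
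$$\mu=L_\tau-\sum_j\chi_j(\tau)X_j\nabla_j,\qquad a_j=[\bar D,\nabla_j]$$
are linear over the $(0,*)$-forms. They satisfy $[\bar D,a_j]=0$ and $[\bar D,\mu]=-\sum_j\chi_j(\tau)X_ja_j$. Hence
$$R_G=\mu+\sum_j\theta_ja_j$$
is a $\delta$-closed element of degree zero in $W_1\otimes\End G$. Define $R_G'$ in the same way, using $\tau'$ and the $\theta_j'$.

\begin{lemma}\label{traces}
For all $k,l\geq0$, we have $\tr\big(R_E^k\,(R_E')^l\big)\equiv_{k+l}\Lambda\big(\tau^k(\tau')^l\big)$.
\end{lemma}
\begin{proof}
If $\nabla_j$ is replaced by $\nabla_j+b_j$, then $R_G$ changes by $-\delta(\sum_j\theta_jb_j)$, and similarly for $R_G'$. The supertrace $\str:\sA\otimes\End F\to\sA$ commutes with $\delta$. It follows from (\ref{product}) that $\str\big(R_F^k(R_F')^l\big)$ is independent of the connections, up to $\equiv_{k+l}$. We compute it in two ways.

First take the connections for which homogeneous bases of the $F_i$ are parallel. Then $\mu$ is diagonal, with entry $\chi(\tau)$ on $S(-\chi)$, while $a_j=-\partial D/\partial X_j$ maps $F_i$ to $F_{i-1}$. A product containing some $a_j$ has supertrace zero. So the supertrace is $\sum_\chi\beta_\chi\chi(\tau)^k\chi(\tau')^l=\Lambda\big(\tau^k(\tau')^l\big)$.

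Next, the sequence $0\to F_m\to\dots\to F_0\to E\to0$ is an exact sequence of bundles on $U$, so it splits smoothly. As in Baum and Bott \cite{B-B}, we may then choose connections on the $F_i$ which, together with the given one on $E$, commute with all the maps in the sequence. Now $R_F$ and $R'_F$ preserve each $F_i$. Together with $R_E$ and $R_E'$, they are endomorphisms of this split exact sequence, with scalars extended to the commutative ring $\sA^0$ of elements of degree zero. By additivity of the trace, the supertrace is $\tr\big(R_E^k(R_E')^l\big)$.
\end{proof}

The next proposition gives the relations on which the paper depends. When $g$ is a power of $\tau$, they only express the vanishing of the Chern classes above the rank. What is new is that $g$ is arbitrary.

\begin{proposition}\label{relations}
For every $\tau\in\ft$ and every polynomial $g$ on $\Gamma\otimes\C$ of degree at most $n-r$,
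$$\sum_\chi\beta_\chi\,P_\tau\big(\chi(\tau)\big)\,g(\chi)=0.$$
\end{proposition}
\begin{proof}
Powers of linear functions span the polynomials, so we may take $g=(\tau')^l$ with $l\leq n-r$. Locally $R_E$ is an $r\times r$ matrix over a commutative ring. Write $\det(x-R_E)=\sum_{i=0}^r(-1)^i\sigma_ix^{r-i}$, with $\sigma_i\in\sA^0$. By the Cayley--Hamilton theorem, $\sum_i(-1)^i\sigma_iR_E^{r-i}=0$. Multiplying by $(R_E')^l$ and taking the trace, we get
$$\sum_{i=0}^r(-1)^i\sigma_i\,\tr\big(R_E^{r-i}(R_E')^l\big)=0.$$
Newton's identities express $\sigma_i$ as a weighted homogeneous polynomial in the $\tr R_E^k$, and $c_i(\tau)$ as the same polynomial in the $\Lambda(\tau^k)$. So $\sigma_i\equiv_ic_i(\tau)$, by Lemma \ref{traces} and (\ref{product}). Using these once more gives
$$\sum_{i=0}^r(-1)^ic_i(\tau)\,\Lambda\big(\tau^{r-i}(\tau')^l\big)\equiv_{r+l}0.$$
The left side is the constant in the statement. Since $r+l\leq n$, it vanishes by Lemma \ref{constants}.
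\end{proof}

When $n\geq 2r$, these relations make the moment matrix of $\Lambda$ flat in the sense of Curto and Fialkow \cite{C-F}; see also \cite{L-M}. The construction of commuting operators in the next proof comes from that theory.

\begin{theorem}\label{linear factors}
Let $n\geq 2r$. Then there are $\lambda_1,\dots,\lambda_r\in\Gamma\otimes\C$ such that
$$P(x)=(x-\lambda_1)\cdots(x-\lambda_r).$$
\end{theorem}
\begin{proof}
Let $V_k$ be the space of polynomials of degree at most $k$ on $\Gamma\otimes\C$. Let $J\subset V_r$ be the kernel of the symmetric form $\langle f,g\rangle=\Lambda(fg)$ on $V_r$, and let $B=V_r/J$. By Proposition \ref{relations}, the polynomial $P_\tau(\tau)$ lies in $J$ for every $\tau$. Its leading form is $\tau^r$, and these forms span all forms of degree $r$. Hence $V_r=V_{r-1}+J$.

For $\tau\in\ft$, define $T_\tau:B\to B$ by $T_\tau[f]=[\tau f]$, where $f\in V_{r-1}$. To see that this is well defined, let $f\in V_{r-1}\cap J$. Then $\langle\tau f,g\rangle=\langle f,\tau g\rangle=0$ for $g\in V_{r-1}$, and $\langle \tau f,g\rangle=0$ for $g\in J$, so $\tau f\in J$. The operators $T_\tau$ are self-adjoint and depend linearly on $\tau$. They commute, because for $f,g\in V_{r-1}$ the number
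$$\langle T_{\tau'}T_\tau[f],[g]\rangle=\langle T_\tau[f],T_{\tau'}[g]\rangle=\Lambda(\tau\tau'fg)$$
is symmetric in $\tau,\tau'$. So they can be put in triangular form simultaneously. Thus there is a finite set $\Sigma\subset\Gamma\otimes\C$ such that the eigenvalues of $T_\tau$ are the numbers $\lambda(\tau)$, $\lambda\in\Sigma$.

Fix $\tau$, and let $\rho_1,\dots,\rho_r$ be the roots of $P_\tau$. For $k\leq r$ we have $T_\tau^k[1]=[\tau^k]$. It follows that $P_\tau(T_\tau)[1]=0$, and that
$$\langle T_\tau^k[1],[1]\rangle=\rho_1^k+\dots+\rho_r^k$$
for $k\leq r$. Both sides obey the linear recursion given by $P_\tau$, so they agree for all $k$. Therefore
$$\langle(x-T_\tau)^{-1}[1],[1]\rangle=\sum_{i=1}^r\frac1{x-\rho_i},$$
and each $\rho_i$ is an eigenvalue of $T_\tau$. So the hypersurface $P=0$ in $\C\times\ft$ is contained in the union of the hyperplanes $x=\lambda$, $\lambda\in\Sigma$. Every irreducible factor of $P$ is then a multiple of some $x-\lambda$, and $P$ is monic in $x$.
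\end{proof}

In rank two, the Chern polynomial can be read from the zero scheme of a section. This is a standard computation of multidegrees (\cite{M-S}, Chapter 8).

\begin{lemma}\label{multidegree}
Suppose there is a graded exact sequence $0\to S\to M\to I(-\gamma)\to0$, where $I$ is an ideal of codimension two. Then
$$P(x)=x^2-\gamma x+\sum_{j<k}m_{jk}\chi_j\chi_k,$$
where the $m_{jk}$ are non-negative integers whose sum is the degree of $S/I$. If $I$ has radical $(X_0,X_n)$, then only $m_{0n}$ is non-zero.
\end{lemma}
\begin{proof}
The power series $\ch=\sum\beta_\chi e^\chi$ is defined for any finitely generated graded module, and depends only on its Hilbert series. So we may compute $\ch(S/I)$ from an initial ideal $I_0$ of $I$. The module $S/I_0$ has a filtration whose quotients are shifts of modules $S/(X_{j_1},\dots,X_{j_c})$ with $c\geq2$, and such a module has $\ch=\prod_i(1-e^{\chi_{j_i}})$. Let $m_{jk}$ count the occurrences of $S/(X_j,X_k)$. Then $\ch(S/I)$ begins with $\sum m_{jk}\chi_j\chi_k$. Now compare the terms of degree one and two in $\ch(M)=1+e^\gamma(1-\ch(S/I))$. For the last assertion, note that $I_0$ then contains powers of $X_0$ and $X_n$.
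\end{proof}

\section{Bundles of rank $r$ with a $\C^*$ symmetry, with $n\geq 2r$}

\begin{definition}
A bundle $\sE$ on \pee n has a $\C^*$ symmetry if there is a non-trivial algebraic action of $\C^*$ on \pee n such that $g^*\sE\cong\sE$ for all $g\in\C^*$.
\end{definition}

The pairs consisting of an element $g$ and an isomorphism $g^*\sE\cong\sE$ form a linear algebraic group which maps onto $\C^*$. Some one-dimensional torus in this group also maps onto $\C^*$. So, after multiplying the weights by a positive integer, we may assume that the action lifts to $\sE$. In suitable coordinates, $S$ and $M=H^0_*(\sE)$ are then graded by $\Gamma=\Z^2$, with
$$\chi_j=(1,w_j),\qquad w_0\leq w_1\leq\dots\leq w_n,\qquad w_0<w_n.$$
Conversely, such a bigrading of $M$ gives a $\C^*$ symmetry. We keep this notation from now on.

We identify $\chi=(d,m)\in\Gamma\otimes\C$ with the affine function
$$\chi(w)=m-dw.$$
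Thus $\chi_j(w)=w_j-w$, and the degree $\chi$ of any non-zero bihomogeneous polynomial satisfies
\begin{equation}\label{signs}
\chi(w_0)\geq0\geq\chi(w_n).
\end{equation}
A point $p\in\pee n$ is fixed when all its non-zero coordinates have the same weight $w$, and we then say that $p$ has weight $w$. The fibre $\sE(p)$ is graded by $\Z$, the value of an element of $M$ of degree $\chi$ having weight $\chi(w)$.

\begin{theorem}\label{integer roots}
Let $\sE$ be a bundle of rank $r$ on \pee n with a $\C^*$ symmetry, where $n\geq2r$. Then the Chern polynomial of $M$ is $\prod_{i=1}^r(x-\lambda_i)$, with $\lambda_i=(a_i,b_i)\in\Z^2$. The bundle $\sE$ has the Chern classes of $\bigoplus_i\sO(-a_i)$. At a fixed point of weight $w$, the weights of $\sE$ are $\lambda_1(w),\dots,\lambda_r(w)$.
\end{theorem}
\begin{proof}
Theorem \ref{linear factors} gives the factorization with $\lambda_i\in\C^2$. Let $p$ be a fixed point of weight $w$, and let $\tau$ be the map $\chi\mapsto\chi(w)$. The resolution of $M$ stays exact on the fibres at $p$, so $\Lambda(\tau^k)$ is the $k$-th power sum of the weights of $\sE(p)$. These weights are therefore the roots $\lambda_i(w)$ of $P_\tau$.

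In particular $b_i-a_iw_0$ and $b_i-a_iw_n$ are integers, so $a_i$ is rational. For $\tau:(d,m)\mapsto d$, we have $P_\tau(x)=\sum_ic_i(\sE)x^{r-i}$. This is a monic polynomial with integer coefficients, and its roots are the $a_i$. So $a_i\in\Z$, and then $b_i\in\Z$.
\end{proof}

\begin{corollary}\label{semistable}
Let $\sE$ be a slope semistable bundle of rank $r$ on \pee n with a $\C^*$ symmetry, where $n\geq 2r$. Then $\sE\cong\sO(a)^{\oplus r}$ for some $a$.
\end{corollary}
\begin{proof}
Bogomolov's inequality (\cite{H-L}, Theorem 7.3.1) says that $2rc_2(\sE)-(r-1)c_1(\sE)^2\geq0$. This number is $-\sum_{i<j}(a_i-a_j)^2$. So the $a_i$ are equal, and after a twist the Chern classes of $\sE$ vanish. A semistable bundle with vanishing Chern classes is an iterated extension of stable bundles with vanishing Chern classes (\cite{Si}, Theorem 2). These are flat by \cite{U-Y}, hence trivial on \pee n. Since $H^1(\sO)=0$, $\sE$ is trivial.
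\end{proof}

If the least and the greatest weights each occur only once, simple bundles are excluded as well.

\begin{corollary}
Let $\sE$ be a bundle of rank $r\geq2$ on \pee n with a $\C^*$ symmetry, where $n\geq2r$. If $w_0<w_1$ and $w_{n-1}<w_n$, then $\sE$ is not simple.
\end{corollary}
\begin{proof}
The function $h(w)=\min_i\lambda_i(w)$ is concave. Let $p_j$ be the $j$-th coordinate point. Choose a bihomogeneous $s\in M$, of degree $\chi=(d,m)$, with $s(p_0)\neq0$ and $\chi(w_0)=h(w_0)$. After dividing by a power of $X_0$, we may assume that $s$ is not identically zero on the hyperplane $X_0=0$. The local coordinates of this hyperplane at $p_1$ have non-negative weights, so $\chi(w_1)\geq h(w_1)$. The same argument, applied to the greatest weight of $\sE^\vee(p_n)$, gives a non-zero section $s'$ of some $\sE^\vee(d')$. The resulting inequalities are
$$d\leq-\frac{h(w_1)-h(w_0)}{w_1-w_0},\qquad d'\leq\frac{h(w_n)-h(w_{n-1})}{w_n-w_{n-1}}.$$
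By concavity $d+d'\leq0$. So $X_0^{-d-d'}s\otimes s'$ is an endomorphism of $\sE$ of generic rank one.
\end{proof}

We now turn to unstable bundles of rank two. A non-split one would have a section of a very special kind.

\begin{proposition}\label{zero scheme}
Suppose that $\sE$ is a non-split rank two bundle on \pee n, $n\geq4$, with a $\C^*$ symmetry. Then $w_0<w_1$ and $w_{n-1}<w_n$. After a shift of the bigrading, there is an exact sequence
\begin{equation}\label{Serre}
0\to S\to M\to I(-a\chi_0-b\chi_n)\to0,
\end{equation}
where $a,b$ are positive integers and $I$ is the ideal of a locally complete intersection of degree $ab$ supported on the linear space $X_0=X_n=0$.
\end{proposition}
\begin{proof}
Let $s\in M$ be a non-zero bihomogeneous element of least standard degree, and shift so that $\deg s=(0,0)$. The zero scheme $Z$ of $s$ contains no divisor. It is not empty, since $\sE$ is not an extension of line bundles. So $Z$ is a locally complete intersection of codimension two, and wedging with $s$ gives a bigraded sequence $0\to S\to M\to I(-\gamma)\to0$, where $I$ is the ideal of $Z$. By Theorem \ref{integer roots} and Lemma \ref{multidegree}, we have $\gamma=\lambda_1+\lambda_2$ and
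\begin{equation}\label{class}
\lambda_1(w)\lambda_2(w)=\sum_{j<k}m_{jk}(w_j-w)(w_k-w).
\end{equation}
In particular $a_1a_2=\deg Z>0$. By Corollary \ref{semistable}, $\sE$ is not semistable. As $H^0(\sE(-1))=0$, this gives $-a_1-a_2=c_1(\sE)<0$. So $a_1,a_2>0$, and the functions $\lambda_i(w)$ are strictly decreasing. The right side of (\ref{class}) is positive outside the interval $[w_0,w_n]$, hence
\begin{equation}\label{ends}
\lambda_i(w_0)\geq0\geq\lambda_i(w_n),\qquad i=1,2.
\end{equation}

Let $p$ be a fixed point of weight $w$, where $w$ is $w_0$ or $w_n$. If $p\notin Z$, then $s(p)$ is a non-zero vector of weight $0$, so at least one $\lambda_i(w)$ vanishes.

We claim that if $p\in Z$, then both vanish. Choose bihomogeneous $s_1,s_2\in M$ whose values form a basis of $\sE(p)$, with weights $\lambda_1(w),\lambda_2(w)$. Their images in $I$ generate the ideal of $Z$ at $p$, so both images are non-zero polynomials. The degrees $\deg s_i-\gamma$ of these polynomials take the values $-\lambda_2(w)$ and $-\lambda_1(w)$ at $w$. The claim follows by comparing (\ref{signs}) and (\ref{ends}).

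Neither $\lambda_i$ can vanish at both $w_0$ and $w_n$. So exactly one vanishes at $w_0$, the other vanishes at $w_n$, and $Z$ contains no fixed point of weight $w_0$ or $w_n$. After renumbering, $\lambda_1=a\chi_0$ and $\lambda_2=b\chi_n$, with $a=a_1$ and $b=a_2$.

If a point has a non-zero coordinate of weight $w_0$, then the closure of its orbit contains a fixed point of weight $w_0$, and likewise for $w_n$. Since $Z$ is invariant, all the coordinates of weight $w_0$ or $w_n$ vanish on its support. As $Z$ has codimension two, $X_0$ and $X_n$ are the only such coordinates, and the support is $X_0=X_n=0$.
\end{proof}

Thus $Z$ is a family of finite schemes, supported at the origin of the plane with coordinates $u=X_0$, $v=X_n$. We will degenerate this family by means of its inverse system.

Let $\epsilon$ be a linear functional on $\C[u,v]$ which vanishes on a power of $(u,v)$. Its \emph{support} is the finite set of pairs $(i,j)$ of positive integers with $\epsilon(u^{i-1}v^{j-1})\neq0$. Its \emph{rank} is the rank of the bilinear form $(f,g)\mapsto\epsilon(fg)$.

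\begin{lemma}\label{rectangle}
Let $\epsilon\neq0$, and let $(i,j)$ be the lexicographically largest element of its support. Then $\epsilon$ has rank at least $ij$. If every $(i',j')$ in the support has $i'\leq i$ and $j'\leq j$, then the rank is $ij$.
\end{lemma}
\begin{proof}
For $0\leq p<i$ and $0\leq q<j$, the largest element in the support of $f\mapsto\epsilon(u^pv^qf)$ is $(i-p,j-q)$. So these $ij$ functionals are independent. Under the second hypothesis, $\epsilon$ vanishes on the ideal $(u^i,v^j)$.
\end{proof}

\begin{theorem}\label{rank two}
Let $\sE$ be a rank two bundle on \pee n, $n\geq4$, with a $\C^*$ symmetry. Then $\sE$ splits.
\end{theorem}
\begin{proof}
Suppose not, and take the sequence (\ref{Serre}). We will construct a module with a third grading which contradicts Theorem \ref{linear factors}.

\vskip 5pt
\noindent{\bf Step 1} The inverse system of $Z$.

Let $A=\C[X_1,\dots,X_{n-1}]$, so that $S=A[u,v]$, and let $Q=S/I$. This is a finite $A$-module. Since $Z$ is Cohen--Macaulay, $Q$ is locally free of rank $ab$ over $\C^{n-1}\setminus\{0\}$. Duality gives
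\begin{equation}\label{duality}
\Ext^1_S(I,S)\cong\Ext^2_S(Q,S)\cong\Hom_A(Q,A)(\chi_0+\chi_n).
\end{equation}
So the class of (\ref{Serre}) is an $A$-linear map $\epsilon:S\to A$ which vanishes on $I$. The polynomials $e_{ij}=\epsilon(u^{i-1}v^{j-1})$, almost all zero, are bihomogeneous of degree
$$\gamma_{ij}=(a+i)\chi_0+(b+j)\chi_n.$$
For $y\in\C^{n-1}\setminus\{0\}$, let $\epsilon_y$ be the functional on $\C[u,v]$ with values $e_{ij}(y)$. Since $M$ is locally free on $U$, the element $\epsilon$ generates $\Hom_A(Q,A)$ as a $Q$-module away from the origin. Hence $\epsilon_y$ has rank $ab$ for every $y\neq0$.

\vskip 5pt
\noindent{\bf Step 2} A third grading.

For $\chi=\xi\chi_0+\zeta\chi_n$, with $\xi,\zeta$ positive rational numbers, put
$$\phi(\chi)=\Big(\frac a\xi+\frac b\zeta\Big)^{-1}=\min_{t\in\mathbf R}\Big(\frac{\xi t^2}a+\frac{\zeta(1-t)^2}b\Big).$$
The second expression shows that $\phi$ is homogeneous of degree one, and that $\phi(\chi)+\phi(\chi')\leq\phi(\chi+\chi')$. We also have
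\begin{equation}\label{hyperbola}
\frac1{\phi(\gamma_{ij})}-1=\frac{ab-ij}{(a+i)(b+j)}.
\end{equation}
For $0<k<n$ we have $w_0<w_k<w_n$, so $\nu_k=\phi(\chi_k)$ is defined. Give $X_k$ the \emph{level} $\nu_k$, give $u$ and $v$ the level $0$, and extend additively to monomials. A monomial of $e_{ij}$ has level at most $\phi(\gamma_{ij})$, with equality if all its variables have the same weight. In particular, if $ij\leq ab$, then all the monomials of $e_{ij}$ have level at most $1$.

Call $y\neq0$ \emph{fixed} if all its non-zero coordinates have the same weight $w$. For such $y$, if $e_{ij}(y)\neq0$ then $\gamma_{ij}$ is a multiple of $(1,w)$. So the pairs $(a+i,b+j)$, for $(i,j)$ in the support of $\epsilon_y$, lie on one ray in the positive quadrant. The largest element $(i,j)$ of the support therefore dominates the others in both coordinates, and $ij=ab$ by Lemma \ref{rectangle}. By (\ref{hyperbola}), the monomials which contribute to this $e_{ij}(y)$ have level exactly $1$. Those which contribute to the other values of $\epsilon_y$ have level less than $1$.

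\vskip 5pt
\noindent{\bf Step 3} The terms of highest level.

Let $\nu$ be the highest level of a monomial in any $e_{ij}$. By Step 2, $\nu\geq1$. Let $\tilde e_{ij}$ be the part of $e_{ij}$ of level $\nu$, and let $\tilde\epsilon:S\to A$ be the $A$-linear map with these values. For $y\neq 0$,
$$\tilde\epsilon_y=\lim_{t\to+\infty}t^{-\nu}\epsilon_{y(t)},\qquad y(t)=(t^{\nu_1}y_1,\dots,t^{\nu_{n-1}}y_{n-1}).$$
Hence $\tilde\epsilon_y$ has rank at most $ab$. Choose $y$ with $\tilde\epsilon_y\neq0$. By Lemma \ref{rectangle}, its support contains a pair with $ij\leq ab$. Then $e_{ij}$ has a monomial of level $\nu$, so $\nu\leq1$. Thus $\nu=1$.

If $y$ is fixed, Step 2 now shows that the support of $\tilde\epsilon_y$ is a single pair with $ij=ab$, so $\tilde\epsilon_y$ has rank $ab$. The set of points of \pee{n-2} at which $\tilde\epsilon$ has rank less than $ab$ is closed. It is invariant under $\C^*$, because $\tilde\epsilon$ is bihomogeneous. As it contains no fixed point, it is empty. So $\tilde\epsilon_y$ has rank $ab$ for every $y\neq0$.

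\vskip 5pt
\noindent{\bf Step 4} The degenerate bundle.

Let $\tilde I=\{f\in S:\tilde\epsilon(fS)=0\}$ and $\tilde Q=S/\tilde I$. The ideal $\tilde I$ has radical $(u,v)$. For large $N$, the module $\tilde Q$ is the quotient of the free $A$-module $S/(u,v)^N$ by the kernel of the form $\tilde\epsilon(fg)$. By Step 3, this form has constant rank away from the origin. So, away from the origin, $\tilde Q$ is locally free over $A$ and $\tilde\epsilon$ generates $\Hom_A(\tilde Q,A)$ as a $\tilde Q$-module.

Grade $S$ by bidegree and level together. The levels are rational, so the degrees lie in a lattice of rank three. In it, $u$ and $v$ have degrees $\tilde\chi_0=(\chi_0,0)$ and $\tilde\chi_n=(\chi_n,0)$. The map $\tilde\epsilon$ is homogeneous and raises the level by $1$. Through (\ref{duality}), applied to $\tilde I$, it defines a graded extension
$$0\to S\to\tilde M\to\tilde I(-\tilde\gamma)\to0,\qquad\tilde\gamma=(a\chi_0+b\chi_n,\,1).$$
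On $U$ the ideal $\tilde I$ has local projective dimension at most one, and the extension class generates $\Ext^1_S(\tilde I,S)$. Hence $\Ext^i_S(\tilde M,S)$ vanishes on $U$ for all $i>0$, and $\tilde M$ is locally free of rank two on $U$. This is Serre's construction.

By Lemma \ref{multidegree}, the Chern polynomial of $\tilde M$ is
$$x^2-\tilde\gamma x+ab\,\tilde\chi_0\tilde\chi_n.$$
Since $n\geq4$, Theorem \ref{linear factors} says that it equals $(x-\tilde\lambda_1)(x-\tilde\lambda_2)$ for two linear forms $\tilde\lambda_1,\tilde\lambda_2$. Their product is $ab\,\tilde\chi_0\tilde\chi_n$, so they are scalar multiples of $\tilde\chi_0$ and $\tilde\chi_n$. Their sum $\tilde\gamma$ therefore has level $0$. But $\tilde\gamma$ has level $1$, a contradiction.
\end{proof}

\begin{corollary}
Let $Y\subset\pee n$, $n\geq4$, be a locally complete intersection subscheme of codimension two, with $\omega_Y\cong\sO_Y(k)$ for some $k$. If $Y$ is invariant under a non-trivial action of $\C^*$ on \pee n, then $Y$ is a complete intersection.
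\end{corollary}
\begin{proof}
Any two components of $Y$ meet, so $H^0(\sO_Y)$ is a local ring. The elements of $\Ext^1(\mathcal I_Y(k+n+1),\sO)\cong H^0(\omega_Y(-k))$ which fail to generate $\omega_Y(-k)$ therefore form a proper linear subspace. Choose an eigenvector for $\C^*$ outside it. The corresponding extension is a rank two bundle with a $\C^*$ symmetry, with a section whose zero scheme is $Y$. This bundle splits by Theorem \ref{rank two}.
\end{proof}

\begin{remark}
For $r=2$ and $r=3$, Theorem \ref{integer roots} and Corollary \ref{semistable} fail when $n=2r-1$. The null correlation bundle on \pee 3 is invariant under $Sp_4$, and Horrocks' rank three bundle on \pee 5 \cite{H2} is invariant under $SL_3$. Both are stable, and their total Chern classes are $1+H^2$ and $1+3H^2$, where $H$ is the hyperplane class. Characteristic zero is also needed, since Tango's indecomposable rank two bundle on \pee 5 in characteristic two is invariant under $G_2$ (\cite{T}, \cite{F}).
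\end{remark}

\end{document}
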